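\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\dd{\,\mathrm d}
\def\e{\varepsilon}
\def\T{\mathcal T}
\def\LL{\mathcal L}
\def\BB{\mathcal B}
\def\HH{\mathcal H}
\def\E{\mathbf E}
\def\oW{\overline W}
\def\uW{\underline W}
\def\mm{\mathfrak m}
\def\ls{\lesssim}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\step}[2]{\smallskip\noindent{\it\underline{Step #1}. #2}.}

\begin{document}

\title[Vlasov-Poisson-Landau with Weak Collisions]{The Vlasov-Poisson-Landau System in a Bounded Domain: Stability Independent of the Collision Frequency}
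\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the multi-species Vlasov-Poisson-Landau system with Coulomb collisions of frequency $\nu\in(0,1]$, in a general bounded domain and a bounded external magnetic field of any size. The wall may reflect specularly all particles below an arbitrarily high speed, and it exchanges a positive fraction of the faster ones with a thermal reservoir. We prove that bounded data, with free energy below a threshold \emph{independent of $\nu$}, give global bounded solutions that relax to equilibrium at the optimal rate $e^{-c\nu t}$. The data need no regularity. The proof combines barriers for the collisionless flow with a De Giorgi argument on two time scales.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Set-up}

\subsection{The Vlasov-Poisson-Landau System}

We are concerned with the stability of a confined plasma whose collisions are arbitrarily weak. Consider finitely many species, with masses $m_i>0$, charges $e_i\in\R$ and densities $F_i(t,x,v)\ge0$, where $x\in\Omega\subset\R^3$ and $v\in\R^3$. The Vlasov-Poisson-Landau (VPL) system with collision frequency $\nu\in(0,1]$ is
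\begin{equation}\label{VPL}
\partial_tF_i+v\cdot\nabla_xF_i+\frac{e_i}{m_i}(\E+v\times\mathbf B)\cdot\nabla_vF_i=\nu\,\mathcal Q_i[F],\qquad F_i|_{t=0}=F_{0,i}.
\end{equation}
The magnetic field $\mathbf B\in L^\infty(\Omega)$ is given. With constants $c_{ij}=c_{ji}>0$,
\[
\mathcal Q_i[F]=\sum_j\frac{c_{ij}}{m_i}\nabla_v\cdot\int_{\R^3}\Phi(v-w)\Big[\frac{F_j(w)\nabla F_i(v)}{m_i}-\frac{F_i(v)\nabla F_j(w)}{m_j}\Big]\dd w,
\]
where $\Phi(z)=|z|^{-1}(I-z\otimes z/|z|^2)$ is the Coulomb kernel.

\subsubsection{Maxwellian and Electric Field}
Fix $\phi_*\in C^1(\overline\Omega)$ and constants $z_i>0$. The equilibrium is
\[
M_i(x,v)=z_i\exp\big(-\tfrac12m_i|v|^2-e_i\phi_*(x)\big),
\]
and the electric field is given by
\begin{equation}\label{Poisson}
\E=-\nabla\phi_*-\nabla\psi,\qquad-\Delta\psi=\rho:=\sum_ie_i\int_{\R^3}(F_i-M_i)\dd v,\qquad\psi|_{\partial\Omega}=0 .
\end{equation}
This is the Poisson equation for $\phi_*+\psi$ with a fixed background charge and a fixed wall voltage. Both enter only through $\phi_*$, which need not be small.

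\subsubsection{Domain and Boundary Condition}
The domain $\Omega$ is bounded and of class $C^2$, with outward normal $n_x$. It may be non-convex, for instance a solid torus. Let $\gamma=\partial\Omega\times\R^3$, $\gamma_\pm=\{(x,v)\in\gamma:\pm v\cdot n_x>0\}$ and $\mathcal R_xv=v-2(v\cdot n_x)n_x$. We impose
\begin{equation}\label{BC}
F_i(t,x,v)=(1-\alpha_i)\,F_i(t,x,\mathcal R_xv)+\alpha_i\,M_i(x,v)\quad\text{on }\gamma_- .
\end{equation}
The coefficients $\alpha_i:\gamma_-\to[0,1]$ are measurable, and we extend them to $\gamma_+$ by reflection. We assume only that, for some $\alpha_0\in(0,1]$ and $R_0<\infty$,
\begin{equation}\label{alpha}
\alpha_i(x,v)\ge\alpha_0\quad\text{when }|v|\ge R_0 .
\end{equation}
Three examples are the following.
\begin{itemize}
\item $\alpha_i=\mathbf 1_{|v|\ge R_0}$. The wall is exactly specular below the speed $R_0$, which may be as large as we like. This models a sheath of finite depth.
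\item $\alpha_i\equiv1$. This is the in-flow condition. The plasma may still be trapped by $\phi_*$ or by $\mathbf B$.
\item $\alpha_i\equiv\alpha_0$, with $\alpha_0$ as small as we like.
\end{itemize}

\subsubsection{Free Energy and H-Theorem}
Put $\ell_i=\log(F_i/M_i)$, $H_i=F_i\ell_i-F_i+M_i\ge0$, and
\[
\HH=\sum_i\iint_{\Omega\times\R^3}H_i\dd v\dd x+\frac12\int_\Omega|\nabla\psi|^2\dd x .
\]
With $\xi_i=\nabla_v\ell_i/m_i$, the dissipation rates of the collisions and of the wall are
\begin{align*}
D&=\frac12\sum_{i,j}c_{ij}\iiint F_i(v)F_j(w)\,\frac{|(v-w)\times(\xi_i(v)-\xi_j(w))|^2}{|v-w|^3}\dd w\dd v\dd x,\\
D_\gamma&=\sum_i\int_\gamma H_i\,(v\cdot n_x)\dd v\dd S_x .
\end{align*}
The H-theorem reads $\HH'=-\nu D-D_\gamma\le0$; see Lemma \ref{Lem:H}.

\subsection{Linearization and Reformulation}
We write \eqref{VPL} as $\T_iF_i=\nu\LL_iF_i$, where
\[
\T_i=\T_0+\frac{e_i}{m_i}(\E+v\times\mathbf B)\cdot\nabla_v,\qquad\T_0=\partial_t+v\cdot\nabla_x,\qquad\LL_iu=\nabla_v\cdot(A_i\nabla_vu-b_iu),
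\]
\[
A_i[F]=\sum_j\frac{c_{ij}}{m_i^2}\,\Phi*F_j,\qquad b_i[F]=\sum_j\frac{c_{ij}}{m_im_j}\,(\nabla\cdot\Phi)*F_j .
\]
With $\BB_iu=u(x,v)-(1-\alpha_i)u(x,\mathcal R_xv)$, condition \eqref{BC} becomes $\BB_iF_i=\alpha_iM_i$, or $\BB_i(F_i-M_i)=0$. We drop the index $i$ when one species is considered. Freezing the coefficients gives the linear problem
\begin{equation}\label{linear}
\T u=\nu\LL u,\qquad\BB u=\alpha M\ \text{ on }\gamma_- .
\end{equation}
Measurable coefficients $(A,b,\E)$ are called \emph{admissible}, with constant $\Lambda$, if $A$ is symmetric and nonnegative and
\[
|A|+|\nabla_v\cdot A|+|b|+|\nabla_v\cdot b|\le\Lambda,\qquad|\E+\nabla\phi_*|\le1 .
\]

\subsection{Definition and Notation}
We write $\br v=(1+|v|^2)^{1/2}$, $B_R=\{|v|<R\}$ and $L=\sup_\Omega|x|$. The norm $\|\cdot\|_p$ is that of $L^p(\Omega\times\R^3)$ or $L^p(\Omega)$, and $\|\cdot\|_{p,R}$ is that of $L^p(\Omega\times B_R)$. The constants $c$, $C$ and those in $\ls$ may depend on $\Omega,m_i,e_i,c_{ij},z_i,\phi_*,\mathbf B,\alpha_0,R_0$ and on the number $K$ in \eqref{data}. Unless we say otherwise, they depend neither on $\nu$ nor on time.

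\begin{definition}
A \emph{solution} on $[0,T]$ is a family $F=(F_i)$ such that $F_i\ge0$, $e^{|v|}F_i$ is bounded, $\nabla_vF_i\in L^2((0,T)\times\Omega\times B_R)$ for all $R$, \eqref{VPL}--\eqref{Poisson} hold in distributions, and the traces (Lemma \ref{Lem:Green}) satisfy the initial and boundary conditions. A solution is \emph{global} if this holds for every $T$.
\end{definition}

\section{Main Results and Ideas}

\subsection{Background and Motivation}

For fixed $\nu$, the Maxwellian is stable for the VPL system on the torus, by Guo \cite{Guo12}. Dong, Guo and Ouyang \cite{DGO} treated general bounded domains with specular reflection, with the tokamak as their motivation, and that paper is our starting point. See also \cite{Deng} for unions of cubes and \cite{DGY} for the relativistic Vlasov-Maxwell-Landau system. For the Landau equation without a field, Carrapatoso and Mischler \cite{CM} built global bounded solutions with Maxwell reflection, Ouyang and Wu \cite{OW} proved well-posedness with in-flow and diffuse reflection, and Kim and Seo \cite{KS} studied boundary-driven steady states.

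In a hot plasma, however, $\nu$ is very small. The results above rely on collisional dissipation to absorb the nonlinear terms, so the admissible perturbations shrink as $\nu\to0$. How large they may be is the stability threshold problem. On the torus, Chaturvedi, Luk and Nguyen \cite{CLN} reached the size $\nu^{1/3}$ in high Sobolev norms, following Bedrossian's work \cite{Bed} on Fokker-Planck collisions. The sharpness of the Sobolev threshold is studied by Zhao and Zi \cite{ZZ}. For Gevrey data, Bedrossian, Zhao and Zi \cite{BZZ1,BZZ2} obtained results that are uniform in $\nu$.

These works on the torus rest on Landau damping and high regularity. Near a curved wall high regularity is lost, and for rough data Landau damping fails even on the torus \cite{LZ}. We show that global existence and relaxation require neither. As far as we know, this is the first result for the three-dimensional VPL system in which the smallness condition is independent of $\nu$ at finite regularity, and the first on the weakly collisional regime in a general bounded domain.

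\subsection{Statement of the Main Theorem}

\begin{theorem}[Main Theorem]\label{Thm:main}
Assume \eqref{alpha} and let $K\ge1$. There are $\delta,c,C>0$, independent of $\nu$, with the following property. Let $\nu\in(0,1]$, and let the measurable data $F_0$ satisfy
\begin{equation}\label{data}
K^{-1}M_i\le F_{0,i}\le Ke^{-|v|},\qquad\HH(0)\le\delta .
\end{equation}
\begin{itemize}
\item {\rm(Existence).} The problem \eqref{VPL}--\eqref{BC} has a global solution.
\item {\rm($L^\infty$ bounds).} Every solution, on any time interval $[0,T]$, satisfies
\[
c\,\mathbf 1_{|v|\le1}\le F_i(t,x,v)\le Ce^{-|v|}.
\]
\item {\rm(Decay).} Every solution satisfies $\HH(t)\le Ce^{-c\nu t}\HH(0)$ and
\[
\|F_i(t)-M_i\|_2^2+\|\E(t)+\nabla\phi_*\|_\infty^4\le Ce^{-c\nu t}\HH(0).
\]
\end{itemize}
\end{theorem}

The next statement shows that the wall does not in general speed up the relaxation, and that the rate is optimal.

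\begin{proposition}[Optimality]\label{Prop:sharp}
Suppose that $\phi_*=0$ and that $\alpha_1=0$ for $|v|<1$. There are data satisfying \eqref{data}, with $K$ fixed and $\HH(0)>0$ arbitrarily small, such that $\HH(t)\ge c\,\HH(0)$ for all $\nu\in(0,1]$ and $0\le t\le c/\nu$.
\end{proposition}

\begin{remark}
(1) The theorem covers all $F_{0,i}=M_i(1+h_i)$ with $\|h_i\|_\infty\le\e_0$, where $\e_0$ is independent of $\nu$. It also allows oscillations of any amplitude on sets of small measure. No compatibility condition is needed.

(2) The threshold depends on $\alpha_i$ only through $\alpha_0$ and $R_0$. So if $\HH(0)\le\delta(\nu)$, with $\delta(\nu)\to0$ however slowly, the existence and the $L^\infty$ bounds hold for a family of walls with $R_0(\nu)\to\infty$ and $\alpha_0(\nu)\to0$. These walls become specular in the limit.
\end{remark}

\begin{remark}
The theorem has the following limits. It does not cover the purely specular wall $\alpha_i\equiv0$ of \cite{DGO}, where the field could accelerate a small group of particles without bound. It does not cover mass-conserving diffuse reflection. As in \cite{CM}, we do not prove uniqueness, although the estimates hold for all solutions. Finally, in contrast with \cite{CLN,BZZ2}, we claim no Landau damping.
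\end{remark}

\subsection{Bootstrap Proposition}
In Section \ref{Sec:barrier} we construct functions $\oW,\uW:\overline\Omega\times\R^3\to[0,1]$ and constants $0<k_0\le1\le K_0$. Here $\oW\simeq e^{-|v|}$, while $\uW$ has compact support and equals $1$ for $|v|\le1$. For $k\ge0$ consider the bounds
\begin{equation}\tag{$P_k$}
k_0\uW-k\oW\le F_i\le(K_0+k)\oW\quad\text{for all }i .
\end{equation}
The data will satisfy $(P_0)$. Our bootstrap hypothesis is
\begin{equation}\label{boot}
(P_{k_0/2})\quad\text{and}\quad\|\nabla\psi\|_\infty\le1 .
\end{equation}
It implies $\frac{k_0}2\mathbf 1_{|v|\le1}\le F_i\ls e^{-|v|}$.

\begin{proposition}[Bootstrap Estimates]\label{Prop:boot}
Let $F$ be a solution on $[0,T]$ that satisfies $(P_0)$ at $t=0$ and \eqref{boot} on $[0,T]$. Then, on $[0,T]$,
\[
(P_k)\text{ holds with }k=C\,\HH(0)^{1/240},\qquad\|\nabla\psi\|_\infty\le C\,\HH(0)^{1/4}.
\]
\end{proposition}

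\subsection{Overview and Idea of the Proof}
The self-consistent field may act for a time $1/\nu$, so its total effect on a particle is not small. We never treat it as a perturbation.
\begin{itemize}
\item \emph{Barriers.} The functions $\oW$ and $\uW$ are monotone along the trajectories of every admissible field. Hence the field drops out of the energy estimate for the level sets, and all remaining terms carry a factor $\nu$. The barriers use the multiplier $x\cdot v/|v|$ of Lions and Perthame \cite{LP}; related weights appear in \cite{CM}.
\item \emph{Two time scales.} Over one collision time, that estimate bounds the \emph{average} of $\|\nabla_vg\|^2$ uniformly in $\nu$, where $g$ is the truncated solution. We cut the collision time into unit intervals. On each of them, this gradient bound and free transport give a gain of integrability with constants of order one, the field being just a source term. Averaging over the intervals closes a De Giorgi iteration uniformly in $\nu$. This is the main new point.
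\item \emph{Smallness.} The iteration starts from the measure of a level set, which the free energy controls for all time. The pairing of small entropy with large amplitude goes back to work on the Boltzmann equation; see \cite{DHWY}.
\item \emph{Decay.} We bound $\HH$ by the time integral of $D+D_\gamma$. This is a nonlinear version of the compactness argument of \cite{Guo10,DGO}, in which the boundary values of fast particles replace the conservation laws.
\end{itemize}

\subsection{Organization of the Paper}
Section \ref{Sec:prelim} collects basic estimates, and Section \ref{Sec:ultra} proves the gain of integrability. Section \ref{Sec:barrier} constructs the barriers and solves the linear problem. We prove Proposition \ref{Prop:boot} in Section \ref{Sec:Linf} and the decay in Section \ref{Sec:decay}. Section \ref{Sec:final} contains the proofs of Theorem \ref{Thm:main} and Proposition \ref{Prop:sharp}.

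\section{Preliminaries: Basic Properties and Estimates}\label{Sec:prelim}

\begin{lemma}[Coefficients]\label{Lem:coef}
If $0\le F_j\le K'e^{-|v|}$ for all $j$, then $A_i[F]$ and $b_i[F]$ satisfy the admissibility bounds with $\Lambda\ls K'$. If also $F_i\ge k'$ on $B_1$, then $A_i[F]\gtrsim k'\br v^{-3}I$.
\end{lemma}

\begin{proof}
The upper bounds follow from $\nabla\cdot\Phi=-2z/|z|^3$ and $\nabla\cdot\nabla\cdot\Phi=-8\pi\delta_0$. For the lower bound, $\Phi(z)\xi\cdot\xi=|z|^{-3}|z\times\xi|^2$ and
\[
\int_{B_1}\frac{|(v-w)\times\xi|^2}{|v-w|^3}\dd w\ge\frac1{(1+|v|)^3}\int_{B_1}|w\times\xi|^2\dd w .\qedhere
\]
\end{proof}

We use the following known results. For the first see \cite[Section 4]{Mis}, \cite[Theorem 2.8]{CM} and \cite[Lemma 2.3]{Zhu}. For the second see \cite{Bou} and \cite[Theorem 1.1]{Zhu}.

\begin{lemma}[Traces]\label{Lem:Green}
Let $u$ be bounded and solve $\T_0u=\nabla_v\cdot S_1+S_0$, where $\nabla_vu,S_0,S_1\in L^2((0,T)\times\Omega\times B_R)$ for all $R$. Then $u\in C([0,T];L^2(\Omega\times B_R))$, and $u$ has a trace on $(0,T)\times\gamma$ with the same bounds. If $\Xi\in C^{1,1}$ is piecewise $C^2$, and $\zeta\in C^1([0,T]\times\overline\Omega\times\R^3)$ has compact support, then
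\[
\frac{\dd}{\dd t}\iint\Xi(u)\zeta+\int_\gamma\Xi(u)\zeta\,(v\cdot n_x)=\iint\Xi(u)\T_0\zeta+\Xi'(u)S_0\zeta-S_1\cdot\nabla_v(\Xi'(u)\zeta).
\]
\end{lemma}

\begin{lemma}[Compactness and In-flow Problem]\label{Lem:known}
{\rm(a)} Suppose $\T_0u^n=\nabla_v\cdot S_1^n+S_0^n$ in an open set, with $u^n,\nabla_vu^n,S_0^n,S_1^n$ bounded in $L^2_{\rm loc}$. Then $(u^n)$ is precompact in $L^2_{\rm loc}$.

{\rm(b)} Let $A,a,a_0$ be bounded and measurable, with $A$ symmetric and uniformly elliptic. For initial and incoming data that are $O(e^{-|v|})$, the equation $\T_0u=\nabla_v\cdot(A\nabla_vu)+a\cdot\nabla_vu+a_0u$ has a weak solution on $[0,T]$ with $\br v^2u\in L^\infty$ and $\nabla_vu\in L^2$.
\end{lemma}

\begin{lemma}[Energy Inequality]\label{Lem:energy}
Let the coefficients be admissible. Suppose $\T U=\nu\LL U+h$, where $\br v^2(|U|+|h|)$ is bounded and $\nabla_vU\in L^2((0,T)\times\Omega\times B_R)$ for all $R$. Suppose that $\BB U\le0$ on $\gamma_-$, or that $U\le0$ on $\gamma_-$. Then $g=\max(U,0)$ satisfies
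\begin{gather}
\T(g^2)=\nu\LL(g^2)-2\nu A\nabla_vg\cdot\nabla_vg-\nu(\nabla_v\cdot b)g^2+2hg,\label{g2}\\
\frac{\dd}{\dd t}\|g\|_2^2+2\nu\iint A\nabla_vg\cdot\nabla_vg\le\iint(\nu\Lambda g+2h)\,g .\label{energy}
\end{gather}
In particular, if $h\le0$ and $U\le0$ initially, then $U\le0$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{Lem:Green} with $\Xi(U)=g^2$. Since the force is divergence-free in $v$, this gives \eqref{g2}. Now take a radial cutoff $\zeta=\chi(|v|/n)\ge0$. The boundary term is nonnegative because $g(x,v)\le g(x,\mathcal R_xv)$ on $\gamma_-$. The cutoff errors are $O(n^{-1}\|g\|_2^2)$, because $\nabla_v\cdot A$ is bounded and $(v\times\mathbf B)\cdot\nabla_v\zeta=0$. Let $n\to\infty$. The last claim follows from Gr\"onwall's inequality.
\end{proof}

In the rest of this section, $F$ is a solution satisfying \eqref{boot}. The function $\eta(y)=y\log y-y+1$ satisfies $(\sqrt y-1)^2\le\eta(y)\le(y-1)^2$ and $y\log^2y\ls(1+\log_+y)\eta(y)$. Since $H_i=M_i\eta(F_i/M_i)$,
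\begin{equation}\label{Hpt}
(F_i-M_i)^2\ls e^{-|v|}H_i,\qquad H_i\le(F_i-M_i)^2/M_i,\qquad F_i\ell_i^2\ls\br v^2H_i .
\end{equation}
Let $\mathbf j=\sum e_i\int v(F_i-M_i)\dd v$, so that $\partial_t\rho+\nabla\cdot\mathbf j=0$. By \eqref{Hpt}, $\|\rho\|_2^2+\|\mathbf j\|_2^2\ls\HH$. Also $|\rho|\ls1$. The $W^{2,2}$ and $W^{2,4}$ estimates for \eqref{Poisson} therefore give
\begin{equation}\label{field}
\|\psi\|_{H^2}+\|\partial_t\nabla\psi\|_2\ls\HH^{1/2},\qquad\|\nabla\psi\|_\infty\ls\|\rho\|_4\ls\HH^{1/4}.
\end{equation}
We denote the collisional flux by $J_i=A_i\nabla_vF_i-b_iF_i$. Because $\Phi(z)z=0$,
\begin{equation}\label{J}
J_i=\sum_j\frac{c_{ij}}{m_i}\int\Phi(v-w)F_i(v)F_j(w)\big(\xi_i(v)-\xi_j(w)\big)\dd w .
\end{equation}

\begin{lemma}[H-Theorem]\label{Lem:H}
Let $\omega(x,v)$ be $C^1$ and bounded, with bounded gradient and $|\nabla_v\omega|\ls\br v^{-1}$. Then
\begin{equation}\label{Hloc}
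\frac{\dd}{\dd t}\iint\omega H_i+\int_\gamma\omega H_i\,(v\cdot n_x)=\iint H_i\T_i\omega-e_i\omega\,v\cdot\nabla\psi\,(F_i-M_i)-\nu J_i\cdot\nabla_v(\omega\ell_i).
\end{equation}
Moreover, $H_i(x,v)\le(1-\alpha_i)H_i(x,\mathcal R_xv)$ on $\gamma_-$, and
\begin{equation}\label{Hthm}
\HH'=-\nu D-D_\gamma,\qquad D_\gamma\ge\sum_i\int_{\gamma_+}\alpha_iH_i\,(v\cdot n_x).
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{Lem:Green}, with $\Xi=F_i^2$ and truncations of $\zeta=e^{\br v}$, shows that $e^{|v|}A_i\nabla_vF_i\cdot\nabla_vF_i$ is integrable in $(t,x,v)$. By Lemma \ref{Lem:coef}, so is $\br v^k|\nabla_vF_i|$ for every $k$. Thus velocity cutoffs can be removed below.

Add the Green formula for $\Xi=\int_0^{F_i}\log(y+\e)\dd y$, $\zeta=\omega$, to the one for $\Xi=F_i$, $\zeta=-\omega\log M_i$. For $\omega=1$, all terms other than the integral of $\nu A_i\nabla_vF_i\cdot\nabla_vF_i/(F_i+\e)$ stay bounded as $\e\to0$. Hence $A_i\nabla_vF_i\cdot\nabla_vF_i/F_i$ is integrable. We may then let $\e\to0$ for general $\omega$, by dominated convergence. Since $\T_iM_i=e_i\,v\cdot\nabla\psi\,M_i$, we obtain \eqref{Hloc}.

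Take $\omega=1$ and sum over $i$. Symmetrizing \eqref{J} gives $\sum_i\iint J_i\cdot\nabla_v\ell_i=D$, and $\frac{\dd}{\dd t}\frac12\|\nabla\psi\|_2^2=\int\mathbf j\cdot\nabla\psi$ cancels the field term. The boundary inequalities follow from \eqref{BC} and the convexity of $\eta$.
\end{proof}

\begin{lemma}[Dissipation Bounds]\label{Lem:diss}
For $\omega$ as above and every $R$,
\[
\|J_i\|_2^2\ls D,\qquad\|\nabla_v(F_i-M_i)\|_{2,R}^2\ls_RD+\HH,\qquad\iint|J_i\cdot\nabla_v(\omega\ell_i)|\ls D+\sqrt{D\HH}.
\]
\end{lemma}

\begin{proof}
The Cauchy-Schwarz inequality in \eqref{J} gives
\begin{equation}\label{JD}
\iint F_i^{-1}J_i\cdot A_i^{-1}J_i\le2D,
\end{equation}
and the first bound follows. Next, $J_i=F_i(A_i\nabla_v\ell_i-\beta_i)$, where
\[
\beta_i=m_iA_iv+b_i=\sum_j\frac{c_{ij}}{m_i}\Big[\Phi*\big(v(F_j-M_j)\big)+\frac1{m_j}(\nabla\cdot\Phi)*(F_j-M_j)\Big].
\]
Here we used $\Phi(z)z=0$ and $\nabla_vM_j=-m_jvM_j$. Both kernels belong to $L^1+L^\infty$. Young's inequality and \eqref{Hpt} give $\iint\br v^3F_i|\beta_i|^2\ls\HH$, so $\iint F_i\,\beta_i\cdot A_i^{-1}\beta_i\ls\HH$. The second bound now follows from
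\[
\nabla_v(F_i-M_i)=F_i\nabla_v\ell_i-m_iv(F_i-M_i),\qquad F_i\nabla_v\ell_i=A_i^{-1}(J_i+F_i\beta_i).
\]
The last identity and \eqref{JD} also give $\iint|J_i\cdot\nabla_v\ell_i|\ls D+\sqrt{D\HH}$. Finally, \eqref{JD} and \eqref{Hpt} give $\iint|J_i||\nabla_v\omega||\ell_i|\ls\sqrt{D\HH}$.
\end{proof}

\section{Preliminaries for the Ultraparabolic Equations}\label{Sec:ultra}

The next lemma involves neither $\nu$ nor a boundary condition. Its interior part uses the fundamental solution as in \cite{PP,GIMV}. Its boundary part adapts a multiplier from \cite{CM}.

\begin{lemma}[Non-concentration]\label{Lem:nc}
Let $0\le Y\in C([0,1];L^1(\Omega\times\R^3))$ vanish for $|v|\ge R$ and solve $\T_0Y=\nabla_v\cdot S_1+S_0$, where $S_0,S_1$ vanish for $|v|\ge R$. Put
\[
\mathcal N=\sup_t\|Y(t)\|_1+\int_0^1\big(\|\nabla_vY\|_1+\|S_0\|_1+\|S_1\|_1\big)\dd t .
\]
Then every measurable $\mathcal U\subset(0,1)\times\Omega\times\R^3$ satisfies
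\[
\int_{\mathcal U}Y\le C_{\Omega,R}\,|\mathcal U|^{1/60}\mathcal N .
\]
\end{lemma}

\begin{proof}
Let $d(x)$ be the distance to $\partial\Omega$. Choose $r_0\in(0,1)$ and $N\in C^1(\overline\Omega)$ with $N=\nabla d$ on $\{d<r_0\}$. For $r<r_0$ put $\zeta=\min(d/r,1)$. Lipschitz test functions that vanish on $\partial\Omega$ are allowed, by approximation.

\step1{Near the Boundary}
Test the equation with $\zeta(x)\,v\cdot N(x)$. Since $\T_0(\zeta\,v\cdot N)=r^{-1}\mathbf 1_{d<r}(v\cdot N)^2+O(1)$, we get $\int_{d<r}(v\cdot N)^2Y\ls r\mathcal N$. Integrating in the direction $N$ also gives
\[
\int_{|v\cdot N|<\e}Y\dd v\le2\e\int|\nabla_vY|\dd v\qquad\text{when }d(x)<r .
\]
With $\e=r^{1/3}$ we conclude that $\int_{d<r}Y\ls(r\e^{-2}+\e)\mathcal N\ls r^{1/3}\mathcal N$.

\step2{Interior}
Extended by zero, $\zeta Y$ solves, in the whole space,
\[
(\T_0-\Delta_v)(\zeta Y)=\nabla_v\cdot(\zeta S_1-\zeta\nabla_vY)+\zeta S_0+Y\,v\cdot\nabla\zeta .
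\]
The Kolmogorov kernel $\Gamma(t,x,v;y,w)$ is a Gaussian in $(x,v)$, centered at $(y+tw,w)$, with widths $t^{3/2}$ and $t^{1/2}$. For $p=15/14$ this gives
\[
\|\Gamma(t)\|_{L^p_{x,v}}=Ct^{-2/5},\qquad\|\nabla_w\Gamma(t)\|_{L^p_{x,v}}=Ct^{-9/10}.
\]
Both belong to $L^p(0,1)$. By Duhamel's formula and Minkowski's inequality, $\|\zeta Y\|_{L^p_{t,x,v}}\ls\mathcal N/r$.

\step3{Conclusion}
H\"older's inequality yields $\int_{\mathcal U}Y\ls(|\mathcal U|^{1/15}r^{-1}+r^{1/3})\mathcal N$. Take $r=|\mathcal U|^{1/20}$ if this is less than $r_0$. Otherwise the claim follows from $\int Y\le\mathcal N$.
\end{proof}

\section{Barriers for the Collisionless Flow}\label{Sec:barrier}

\subsection{Construction}
Let $\sigma=x\cdot v/|v|$, so $|\sigma|\le L$ and $|\nabla_v\sigma|\le L/|v|$. There is $C_0$ such that, for every species and every admissible $\E$,
\[
\big|\T|v|\big|\le C_0,\qquad\big|\T\sigma-|v|\big|\le C_0\qquad\text{for }|v|\ge1 .
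\]
Fix $\kappa\in(0,1]$ with $e^{2\kappa L}\le1+\alpha_0/2$; then $\kappa|\sigma|\le1$. Put $R_1=\max(R_0,2,4C_0/\kappa)$. We obtain
\begin{equation}\label{escape}
\T(\kappa\sigma\pm|v|)\ge\tfrac12\kappa|v|,\qquad\T\sigma\ge1\qquad\text{for }|v|\ge R_1 .
\end{equation}
Choose smooth functions $p$ and $q$. We require $p=0$ on $(-\infty,R_1+1]$, $0\le p'\le1$, and $p'=1$ on $[R_1+2,\infty)$. We require $q=1$ on $(-\infty,R_1+1]$, $q'\le0$, and $q=0$ on $[R_1+2,\infty)$. Define
\[
\oW=\exp\big(-p(|v|-\kappa\sigma)\big),\qquad\uW=q(|v|+\kappa\sigma).
\]
Both equal $1$ for $|v|\le R_1$. Also $\oW\simeq e^{-|v|}$, and $\uW=0$ for $|v|\ge R_1+3$.

\begin{lemma}\label{Lem:barrier}
For admissible coefficients the following hold.
\begin{itemize}
\item[(a)] $|\LL\oW|+|\LL\uW|\le\Lambda_1\oW$ with $\Lambda_1=C\Lambda$, and $|\T\oW|+|\T\uW|\ls\br v\oW$.
\item[(b)] $\T\uW\le0\le\T\oW$, and $\T\oW\ge\frac12\kappa|v|\oW$ for $|v|\ge R_1+3$.
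\item[(c)] On $\gamma_-$, $\BB\oW\ge\frac12\alpha\oW$ and $\BB\uW\le(\alpha/\alpha_0)\mathbf 1_{|v|\le R_1+3}$.
\end{itemize}
\end{lemma}

\begin{proof}
The first two $v$-derivatives of both functions are $O(\oW)$, and so are their $x$-derivatives. This gives (a). Part (b) follows from \eqref{escape}, since
\[
\T\oW=p'\,\oW\,\T(\kappa\sigma-|v|),\qquad\T\uW=q'\,\T(\kappa\sigma+|v|).
\]
For $|v|\le R_1$ we have $\BB\oW=\BB\uW=\alpha$. For $|v|>R_1$ we have $\alpha\ge\alpha_0$, so
\[
(1-\alpha)\oW(x,\mathcal R_xv)\le(1-\alpha)(1+\tfrac\alpha2)\oW(x,v)\le(1-\tfrac\alpha2)\oW(x,v),
\]
and $\BB\uW\le\uW\le(\alpha/\alpha_0)\mathbf 1_{|v|\le R_1+3}$. This proves (c).
\end{proof}

We now fix $K_0\ge1$ and $k_0\in(0,1]$ such that, for all $i$,
\begin{equation}\label{K0}
K_0\oW\ge\max(2M_i,Ke^{-|v|}),\qquad k_0\le\min(\alpha_0/2,K^{-1})\,M_i\quad\text{for }|v|\le R_1+3 .
\end{equation}
Then \eqref{data} implies $(P_0)$. For a solution $u$ of \eqref{linear} and $k\ge0$, put
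\[
U_k^+=u-(K_0+k)\oW,\qquad U_k^-=k_0\uW-k\oW-u,\qquad h_k^\pm=(\T-\nu\LL)U_k^\pm .
\]
Lemma \ref{Lem:barrier} and \eqref{K0} give $|h_k^\pm|\ls(1+k)(1+\Lambda)\br v\oW$ and
\begin{equation}\label{sub}
\BB U_k^\pm\le0,\qquad h_k^+\le\nu\Lambda_1(K_0+k)\oW-\T\oW,\qquad h_k^-\le\nu\Lambda_1(K_0+k)\oW .
\end{equation}
Note that the positive terms on the right are all of order $\nu$.

\subsection{The Linear Problem}

\begin{lemma}[Propagation]\label{Lem:prop}
Let $u=O(e^{-|v|})$ solve \eqref{linear} with admissible coefficients. If $u$ satisfies $(P_{k_1})$ at time $t_1$, then it satisfies $(P_{k(t)})$ for $t\ge t_1$, where $K_0+k(t)=(K_0+k_1)e^{\nu\Lambda_1(t-t_1)}$.
\end{lemma}

\begin{proof}
By \eqref{sub}, $(\T-\nu\LL)U^\pm_{k(t)}=h^\pm_{k(t)}-k'\,\oW\le0$. Apply Lemma \ref{Lem:energy}.
\end{proof}

\begin{lemma}[Solvability]\label{Lem:linear}
Let the coefficients be admissible, with $A\ge\lambda\br v^{-3}I$ for some $\lambda>0$. Let $0\le u_0\le K'\oW$ with $K'\ge K_0$. Then \eqref{linear} has a unique solution on $[0,T]$ with $u(0)=u_0$ and $0\le u\le K'e^{\nu\Lambda_1t}\oW$. The norm of $\nabla_vu$ in $L^2((0,T)\times\Omega\times B_R)$ is bounded in terms of $\nu,\lambda,\Lambda,K',T,R$.
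\end{lemma}

\begin{proof}
Uniqueness follows from Lemma \ref{Lem:energy}. For existence, replace $A$ by $A+I/n$ and $v\times\mathbf B$ by $\chi(|v|/n)\,v\times\mathbf B$, where $0\le\chi\le1$ is a cutoff. The force remains divergence-free. Lemmas \ref{Lem:energy} and \ref{Lem:barrier} remain valid, with $\Lambda_1$ replaced by $\Lambda_1^n=\Lambda_1+C/n$.

Starting from $u^0=0$, use Lemma \ref{Lem:known}(b) to define $u^l$ with initial value $u_0$ and incoming value $(1-\alpha)u^{l-1}(t,x,\mathcal R_xv)+\alpha M$. By induction and Lemma \ref{Lem:energy},
\[
0\le u^{l-1}\le u^l\le K'e^{\nu\Lambda_1^nt}\oW ,
\]
and the same holds for the traces. Lemma \ref{Lem:Green}, with $\Xi=u^2$ and a cutoff in $v$, bounds $\nabla_vu^l$ as claimed, uniformly in $l$ and $n$. Let $l\to\infty$ and then $n\to\infty$. The problem is linear, so weak limits of the solutions and of their traces solve \eqref{linear}.
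\end{proof}

\section{Weighted $L^\infty$ Estimates}\label{Sec:Linf}

\begin{proof}[Proof of Proposition \ref{Prop:boot}]
By \eqref{Hthm}, $\HH(t)\le\HH(0)$, so the field bound follows from \eqref{field}. By \eqref{boot} and Lemma \ref{Lem:coef}, the coefficients are admissible with $\Lambda\ls1$, and $A\gtrsim\br v^{-3}I$.

Fix a species and a sign, take $u=F_i$, and let $g=g_k=\max(U_k^\pm,0)$ and $h=h_k^\pm$. We have $g_k(0)=0$ and $g_k\le\oW$, and $g_k=0$ when $k\ge k_0/2$. So we may assume $k\le1$. Extend $g$ by zero to $t<0$.

\step1{Energy Estimate on the Collisional Time Scale}
Add $\nu\|g\|_2^2$ to both sides of \eqref{energy}. By \eqref{sub}, the factor multiplying $g$ on the right is at most $C_1\nu\oW$. For the sign $+$ it is at most $C_1\nu\oW-2\T\oW$, which is nonpositive for
\[
|v|\ge R_2:=\max(R_1+3,\,C_1/\kappa).
\]
For the sign $-$, $g$ vanishes for $|v|\ge R_2$. In both cases,
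\[
\frac{\dd}{\dd t}\|g\|_2^2+\nu\|g\|_2^2+c\,\nu\|\nabla_vg\|_{2,R_2+1}^2\le C\nu\|g\|_{1,R_2}.
\]
Fix $t_1\in[0,T]$ and introduce the probability average
\[
[f]=\nu\int_{-\infty}^{t_1}e^{-\nu(t_1-t)}f(t)\dd t .
\]
Integrating, we obtain
\begin{equation}\label{avg}
\|g(t_1)\|_2^2+\big[\|\nabla_vg\|_{2,R_2+1}^2\big]\ls\big[\|g\|_{1,R_2}\big]\ls\mm(k),
\end{equation}
where
\[
\mm(k)=\sup_{t\le T}\big|\{(x,v)\in\Omega\times B_{R_2+1}:g_k(t,x,v)>0\}\big| .
\]
The parameter $\nu$ now appears only in the average.

\step2{Gain on the Transport Time Scale}
Let $Y=\chi(v)g^2$, where $0\le\chi\in C_c^\infty(B_{R_2+1})$ equals $1$ on $B_{R_2}$. By \eqref{g2}, $\T_0Y=\nabla_v\cdot S_1+S_0$ with
\[
Y+|\nabla_vY|+|S_0|+|S_1|\ls\big(\mathbf 1_{g>0}+|\nabla_vg|^2\big)\mathbf 1_{|v|<R_2+1}.
\]
Here we used that $\nu\le1$, and that $g$, $h$ and the force are bounded on $B_{R_2+1}$. The equation holds across $t=0$, since $g(0)=0$.

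Apply Lemma \ref{Lem:nc} on each interval $I_l=(t_1-l-1,t_1-l)$, $l\ge0$, with $\mathcal U=\{Y>0\}$. As $|\mathcal U|\le\mm(k)$,
\[
\int_{I_l}\|g\|_{2,R_2}^2\dd t\ls\mm(k)^{1/60}\Big(\mm(k)+\int_{I_l}\|\nabla_vg\|_{2,R_2+1}^2\dd t\Big).
\]
Multiply by $\nu e^{-\nu l}$ and sum over $l$. On $I_l$ this weight is comparable to $\nu e^{-\nu(t_1-t)}$, and $\sum_l\nu e^{-\nu l}\ls1$. Hence \eqref{avg} gives
\[
\big[\|g\|_{2,R_2}^2\big]\ls\mm(k)^{1+1/60}.
\]

\step3{Iteration}
By \eqref{avg} and the Cauchy-Schwarz inequality,
\begin{equation}\label{gain}
\|g_k(t_1)\|_2^2\ls\mm(k)^{1/2}\big[\|g_k\|_{2,R_2}^2\big]^{1/2}\ls\mm(k)^{1+1/120}.
\end{equation}
If $k'>k$, then $g_k\ge(k'-k)\oW$ wherever $g_{k'}>0$. Since $t_1$ is arbitrary,
\[
(k'-k)^2\,\mm(k')\ls\mm(k)^{1+1/120}.
\]
Stampacchia's lemma \cite[Chapter II, Lemma B.1]{KSt} yields $\mm(k_*)=0$ for $k_*=C\,\mm(0)^{1/240}$. By \eqref{gain}, $g_{k_*}$ then vanishes for all velocities.

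It remains to bound $\mm(0)$. Where $g_0>0$, \eqref{K0} gives $F_i\ge2M_i$ or $F_i\le M_i/2$. So $H_i\gtrsim1$ on that part of $\Omega\times B_{R_2+1}$, and $\mm(0)\ls\sup_t\HH(t)=\HH(0)$.
\end{proof}

\section{Energy Estimates: Decay of the Free Energy}\label{Sec:decay}

\begin{proposition}[Positivity of the Dissipation]\label{Prop:pos}
Fix an integer $T_0>2L$. There are $\delta_1,c_1>0$, independent of $\nu$, such that every solution satisfying \eqref{boot} on $[t,t+T_0]$, with $\HH(t)\le\delta_1$, obeys
\[
\int_t^{t+T_0}(D+D_\gamma)\dd\tau\ge c_1\HH(t).
\]
\end{proposition}

\begin{proof}
Suppose not. After translating time, we find solutions $F^n$ on $[0,T_0]$, with $\nu_n\in(0,1]$ and coefficients $\alpha_i^n$ satisfying \eqref{alpha}, such that
\[
0<\e_n^2:=\HH^n(0)\to0,\qquad\int_0^{T_0}(D^n+D_\gamma^n)\dd t=o(\e_n^2).
\]
We omit $n$ from the notation and pass to subsequences freely. By \eqref{Hthm},
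\begin{equation}\label{const}
\HH(t)=(1+o(1))\,\e^2\quad\text{uniformly on }[0,T_0].
\end{equation}
Put $u_i=(F_i-M_i)/\e$. Let $\T_i^*$ be $\T_i$ with $\E$ replaced by $-\nabla\phi_*$, so that $\T_i^*M_i=0$. Then
\begin{equation}\label{ueq}
\T_i^*u_i+e_iM_i\,v\cdot\frac{\nabla\psi}\e=\nabla_v\cdot\Big(\nu\frac{J_i}\e+\frac{e_i}{m_i}u_i\nabla\psi\Big).
\end{equation}

\step1{Compactness}
By \eqref{Hpt}, $e^{|v|/2}u_i$ is bounded in $L^\infty_tL^2_{x,v}$. By Lemma \ref{Lem:diss}, $\nabla_vu_i$ is bounded in $L^2((0,T_0)\times\Omega\times B_R)$ for each $R$, and $J_i/\e\to0$ in $L^2$. By \eqref{field}, $\|\nabla\psi\|_\infty\to0$, so the flux on the right of \eqref{ueq} tends to zero in $L^2$. Also by \eqref{field} and the Arzel\`a-Ascoli theorem, $\psi/\e\to\Psi$ in $C([0,T_0];H_0^1(\Omega))$.

Lemma \ref{Lem:known}(a) shows that $u_i$ converges in $L^2_{\rm loc}$ to a limit, which we write as $M_if_i$. Multiply \eqref{ueq} by $2\chi(v)u_i$, with $\chi\ge0$ a cutoff. The bounds just listed show that $Y=\chi u_i^2$ satisfies the hypotheses of Lemma \ref{Lem:nc} on unit time intervals, with $\mathcal N\ls1$. Thus $\chi u_i^2$ is uniformly integrable, and
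\begin{equation}\label{strong}
u_i\to M_if_i\quad\text{in }L^2((0,T_0)\times\Omega\times B_R)\ \text{ for every }R .
\end{equation}

\step2{The Limit is a Collision Invariant}
Write $\sqrt{F_i/M_i}=1+\e G_i/2$. Then $G_i$ is bounded in $L^2(M_i\dd v\dd x\dd t)$, and $u_i=M_i(G_i+\e G_i^2/4)$. Hence $G_i\rightharpoonup f_i$ locally. Since $\int D\dd t=o(\e^2)$,
\[
(v-w)\times\Big\{\frac1{m_i}\nabla_v\big[(1+\tfrac\e2G_j(w))G_i(v)\big]-\frac1{m_j}\nabla_w\big[(1+\tfrac\e2G_i(v))G_j(w)\big]\Big\}\to0
\]
in $L^2_{\rm loc}$. So $X_i=\nabla_vf_i/m_i$ satisfies $(v-w)\times(X_i(v)-X_j(w))=0$ in distributions.

This relation is preserved when all $X_i$ are mollified with the same kernel. For smooth fields, the case $i=j$ shows that $\nabla_vX_i$ is a multiple of the identity, and this multiple is then constant in $v$. The case $i\ne j$ shows that all $X_i$ coincide. Therefore
\[
f_i=\mathfrak a_i(t,x)+m_i\big(\mathfrak b(t,x)\cdot v+\tfrac12\mathfrak c(t,x)|v|^2\big),
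\]
with coefficients in $L^2((0,T_0)\times\Omega)$.

\step3{The Limit is Zero}
Let $S=\{R_1<|v|<R_1+1\}$. By \eqref{alpha}, \eqref{Hpt} and \eqref{Hthm}, the outgoing trace of $u_i$ tends to zero on $S$ in $L^2(|v\cdot n_x|\dd v\dd S_x\dd t)$. So does the incoming trace, because $\BB_iu_i=0$.

Test \eqref{ueq} with $\zeta/M_i$, where $\zeta\in C_c^\infty((0,T_0)\times\R^3\times S)$. The boundary terms vanish in the limit. Extending $f_i$ and $\Psi$ by zero outside $\Omega$, we obtain
\[
\T_i^*f_i+e_i\,v\cdot\nabla\Psi=0\quad\text{in }(0,T_0)\times\R^3\times S .
\]
The left side is a polynomial in $v$, so all its coefficients vanish. The cubic terms give $\nabla\mathfrak c=0$, and so $\mathfrak c=0$, since it has compact support in $x$. The quadratic terms then give $\nabla\mathfrak b+\nabla\mathfrak b^T=0$. Thus $\mathfrak b$ is a rigid motion with compact support, and $\mathfrak b=0$. The linear terms give $\mathfrak a_i=-e_i\Psi$ in the same way.

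The bound on $e^{|v|/2}u_i$ allows us to pass to the limit in \eqref{Poisson}:
\[
-\Delta\Psi+\Big(\sum_ie_i^2\int M_i\dd v\Big)\Psi=0,\qquad\Psi(t)\in H_0^1(\Omega).
\]
Hence $\Psi=0$ and $f_i=0$. By \eqref{strong} and \eqref{Hpt},
\begin{equation}\label{slow}
\sup_t\|\nabla\psi\|_2^2+\sum_i\int_0^{T_0}\!\!\iint_{|v|\le R_1+1}H_i=o(\e^2).
\end{equation}

\step4{Fast Particles}
Use \eqref{Hloc} with $\omega=\chi(|v|)\sigma$, where $0\le\chi\le1$ vanishes for $|v|\le R_1$ and equals $1$ for $|v|\ge R_1+1$. By \eqref{escape}, $\T_i\omega\ge1$ for $|v|\ge R_1+1$, and $\T_i\omega$ is bounded elsewhere. Sum over $i$ and integrate in time.

The terms at $t=0$ and $t=T_0$ contribute at most $2L\e^2$. The boundary term is $O(\int D_\gamma\dd t)$, by \eqref{alpha} and Lemma \ref{Lem:H}. The field term is $O(\e\sup_t\|\nabla\psi\|_2)$, by \eqref{Hpt}. The collision term is $o(\e^2)$, by Lemma \ref{Lem:diss}. Together with \eqref{slow}, this gives
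\[
\int_0^{T_0}\HH\dd t\le(2L+o(1))\,\e^2 .
\]
This contradicts \eqref{const}, because $T_0>2L$.
\end{proof}

\section{Proof of the Main Theorem: Global Existence and Stability}\label{Sec:final}

\subsection{Proof of Theorem \ref{Thm:main}}
Choose $\delta\le\delta_1$ so small that the conclusions of Proposition \ref{Prop:boot} imply
\begin{equation}\label{better}
(P_{k_0/4})\quad\text{and}\quad\|\nabla\psi\|_\infty\le\tfrac12 .
\end{equation}
By $(P_0)$ and \eqref{field}, we may assume that \eqref{better} also holds at $t=0$.

\step1{A Truncated System}
Given $G=(G_i)$ with $0\le G_i\ls\oW$, put
\[
\widetilde G_i=\min\Big\{\max\big\{G_i,\,k_0\uW-\tfrac{k_0}2\oW\big\},\,(K_0+\tfrac{k_0}2)\oW\Big\}.
\]
Let $\widetilde\E=-\nabla\phi_*-\Pi(\nabla\psi[G])$, where $\Pi$ is the projection onto the closed unit ball. By Lemma \ref{Lem:coef}, the coefficients $(A_i[\widetilde G],b_i[\widetilde G],\widetilde\E)$ satisfy the hypotheses of Lemma \ref{Lem:linear}, with $\Lambda$ and $\lambda$ independent of $G$. Let $\mathcal S(G)$ be the solution of \eqref{linear} with these coefficients and data $F_0$.

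The map $\mathcal S$ sends the closed convex set
\[
\{G\in L^2((0,1)\times\Omega\times\R^3):0\le G_i\le K_0e^{\nu\Lambda_1t}\oW\}
\]
into itself. Its image is precompact, by Lemma \ref{Lem:known}(a) and the pointwise bound. If $G^n\to G$ in this set, then the coefficients converge boundedly and locally in measure. Every limit point of $\mathcal S(G^n)$ therefore solves the linear problem for $G$, and equals $\mathcal S(G)$ by uniqueness. So $\mathcal S$ is continuous, and Schauder's theorem gives a fixed point. Repeating this on $[1,2],[2,3],\dots$, with larger constants $K'$ in Lemma \ref{Lem:linear}, gives a global solution of the truncated system. It solves \eqref{VPL}--\eqref{BC} for as long as \eqref{boot} holds.

\step2{Bootstrapping}
Let $F$ be either this function or any solution on $[0,T]$. By Lemma \ref{Lem:Green} and the exponential bound, $F$ is continuous in time with values in $L^2$, and $\rho$ is continuous with values in $L^4$. So $\|\nabla\psi(t)\|_\infty$ is continuous, and \eqref{boot} is a closed condition in time.

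Let $[0,t_1]$ be the largest interval on which \eqref{boot} holds, and suppose $t_1<T$. Proposition \ref{Prop:boot} gives \eqref{better} at $t_1$. Then $\|\nabla\psi\|_\infty\le1$ on a slightly longer interval. There the coefficients are admissible, with a constant $\Lambda$ that may depend on the solution. Lemma \ref{Lem:prop} shows that $(P_{k_0/2})$ also persists beyond $t_1$, a contradiction. Hence \eqref{boot} holds throughout. This proves the existence statement and the $L^\infty$ bounds.

\step3{Decay}
Since $\nu\le1$, \eqref{Hthm} and Proposition \ref{Prop:pos} give
\[
\HH(t+T_0)\le\HH(t)-\nu\int_t^{t+T_0}(D+D_\gamma)\dd\tau\le(1-c_1\nu)\HH(t).
\]
As $\HH$ is nonincreasing, iteration yields $\HH(t)\le Ce^{-c\nu t}\HH(0)$. The remaining estimates follow from \eqref{Hpt} and \eqref{field}. \qed

\subsection{Proof of Proposition \ref{Prop:sharp}}
We use an energy-Casimir functional, as in \cite{Rein}. Choose a nonzero radial $\vartheta\in C_c^\infty(\{\frac14<|v|<\frac12\})$ with $\int\vartheta\dd v=0$. Let $F_{0,1}=G:=M_1+\e\vartheta$, and $F_{0,i}=M_i$ for $i\ne1$. For small $\e$, \eqref{data} holds with a fixed $K$. Moreover $\psi(0)=0$, $\HH(0)\simeq\e^2$, and $G$ is strictly decreasing in $|v|$.

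Define $\Xi$ by $\Xi(0)=0$ and $\Xi'(G(v))=\log(M_1/G)(v)$, with $\Xi'=0$ outside the range of $G$. Then $\Xi'$ is supported in a fixed compact subset of $(0,\infty)$, and $|\Xi''|\ls\e$. The function
\[
y\mapsto M_1\eta(y/M_1)+\Xi(y)
\]
has a critical point at $y=G(v)$, and its second derivative is at least $1/(2y)$. Let $\Theta(y,v)$ be this function minus its minimum value. Then $\Theta(F_1,v)\gtrsim(F_1-G)^2$.

Let $\widetilde\HH$ be $\HH$ with $H_1$ replaced by $\Theta(F_1,v)$. Thus $\widetilde\HH=\HH+\iint\Xi(F_1)-{\rm const}$, and $\widetilde\HH(0)=0$. Since $G$ is radial and equals $M_1$ wherever $\alpha_1>0$, we have $\BB_1(F_1-G)=0$. By convexity, the boundary flux of $\Theta$ is nonnegative. It equals the flux of $H_1+\Xi(F_1)$, because radial functions carry no flux.

The function $\Xi(F_1)$ vanishes outside a fixed ball $B_R$. Lemmas \ref{Lem:Green}, \ref{Lem:H} and \ref{Lem:diss} therefore give
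\[
\widetilde\HH'\le-\nu D+C\nu\e\,\|\nabla_vF_1\|_{2,R}\|J_1\|_2\le-\nu D+C\nu\e\,(\sqrt D+D)\le C\nu\e^2 .
\]
Hence $\|F_1(t)-G\|_2^2\ls\e^2\nu t$. Since $\|G-M_1\|_2\simeq\e$, for $t\le c/\nu$ we obtain
\[
\HH(t)\gtrsim\|F_1(t)-M_1\|_2^2\gtrsim\e^2\gtrsim\HH(0).\qed
\]

\end{document}
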